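\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Conj}[Th]{Conjecture}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Fl}{\mathbf{F}_{\ell}}
\newcommand{\Flb}{\overline{\mathbf{F}}_{\ell}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\Sb}{S_{\mathrm{bad}}}
\newcommand{\Sa}{S_{\mathrm{avoid}}}
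\newcommand{\Rps}{\mathfrak{R}^{\mathrm{ps}}}

\begin{document}
\title[Local-global compatibility beyond CM fields]{Local-global compatibility for mod $\ell$ automorphic forms beyond CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hevesi has conjectured, for every number field, that Hecke eigensystems in the torsion cohomology of $\GL_n$ have Galois determinants compatible with the action of the Bernstein centre at ramified places. We prove this with $\mathbf{F}_2$-coefficients, at all odd places, for every field obtained from a totally real field by successively adjoining square roots. For odd $\ell$ we prove it with $\Fl$-coefficients for $\ell$-extensions of CM fields containing $\zeta_\ell$, under Hevesi's splitting hypotheses. The proof transports the Bernstein centre by Smith theory, after moving the given place to one of degree one over an auxiliary CM field.
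\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Fix a number field $F$, an integer $n\geq1$ and a prime $\ell$. Langlands reciprocity, in the form that includes torsion, attaches a Galois representation to each system of Hecke eigenvalues in the Betti cohomology of the locally symmetric spaces $X_K$ of $\GL_n/F$. It also predicts the restriction of this representation to each decomposition group. At the places prime to $\ell$, Hevesi \cite{Hev26} has made the prediction precise as follows.

For a finite place $v\nmid\ell$, let $\mathfrak{Z}_v$ be the Bernstein centre of $\GL_n(F_v)$ over $\Z_\ell$, and let $\Rps_{F_v,n}$ be the ring of functions on the moduli space of $n$-dimensional determinants of the Weil group of $F_v$. The theorem of Helm--Moss \cite{HM18} provides a homomorphism
\[
\Phi_{F_v,n}:\Rps_{F_v,n}\to\mathfrak{Z}_v
\]
that interpolates the Tate-normalised semisimple local Langlands correspondence; see \cite[\S2.2]{Hev26}. For a finite set $S$ of finite places containing those above $\ell$, let $\mathbf{T}^S(K,m)$ be the ring of endomorphisms of $H^*(X_K,\Z/\ell^m)$ generated by the $\mathfrak{Z}_v$ with $v\notin S$. The composite $\Rps_{F_v,n}\to\mathfrak{Z}_v\to\mathbf{T}^S(K,m)$ classifies a continuous $n$-dimensional determinant $\cD_v$ of $G_{F_v}$.

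\begin{Conj}[{\cite[Conjecture 1.4]{Hev26}}]\label{conj}
Let $\Sa\subset\Sb$ be finite sets of finite places containing those above $\ell$. Let $K\leq\GL_n(\A_F^\infty)$ be a good subgroup with $K_v=\GL_n(\mathcal{O}_{F_v})$ for $v\notin\Sb$. There are an integer $N$ depending only on $n$ and $[F:\Q]$, an ideal $I\leq\mathbf{T}^{\Sa}(K,m)$ with $I^N=0$, and a continuous $n$-dimensional determinant
\[
D:G_{F,\Sb}\to\mathbf{T}^{\Sa}(K,m)/I
\]
such that $D|_{G_{F_v}}=\cD_v$ for every finite place $v\notin\Sa$.
\end{Conj}

We have taken the product over maximal ideals of the statement in \cite{Hev26}. The previous results towards it are the following.
\begin{itemize}
\item Scholze \cite{Sch15} constructs $D$ over totally real and CM fields and proves compatibility at the unramified places.
\item Hevesi \cite{Hev26}, extending \cite[Theorem 3.1.1]{ACC23}, treats ramified places when $F$ is CM and their residue characteristics split in imaginary quadratic subfields of $F$.
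\end{itemize}
Both arguments find $X_K$ in the boundary of a Shimura variety, which forces $F$ to be totally real or CM.

\subsection{Results of this paper}
Call a finite extension an \emph{$\ell$-tower} if it is a (possibly empty) succession of cyclic extensions of degree $\ell$. We consider $\ell$-towers $F/F_0$ of two kinds.
\begin{enumerate}
\item[(a)] $\ell=2$ and $F_0$ is totally real.
\item[(b)] $\ell$ is odd and $F_0$ is a CM field containing $\zeta_\ell$ and an imaginary quadratic field.
\end{enumerate}
Case (a) contains every quadratic extension of a totally real or CM field, of any signature. It also contains the fields $\Q(2^{1/2^k})$, and the fields $\Q(C[2^k])$ for elliptic curves $C/\Q$ of positive discriminant. Case (b) contains $\Q(\zeta_3,\sqrt[3]{2})$ for $\ell=3$.

\begin{Th}\label{main}
Let $F/F_0$ be an $\ell$-tower of kind (a) or (b). Let $\Sigma$ be a finite set of primes containing $\ell$ and the primes ramified in $F$, and let $\Sb$ be the set of places above $\Sigma$. In case (b), assume that the residue characteristic of each $v\in\Sb\setminus\Sa$ splits in an imaginary quadratic subfield of $F_0$. Then Conjecture \ref{conj} holds for $m=1$ and all $n$.
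\end{Th}

In case (a) one may take $\Sa$ to be the set of $2$-adic places. There is no condition on the maximal ideals, on the level at $\Sb$, or on the cohomological degree.

\begin{Rem}\label{limits}
We do not prove the conjecture for general $m$. By d\'evissage, Theorem \ref{main} gives its conclusion for every $m$ with $N$ replaced by $mN$. This is too weak to produce Galois representations in characteristic $0$. The obstacle is that the Brauer homomorphism of \S\ref{brauer} is multiplicative only modulo $\ell$.

If $F$ contains no imaginary quadratic field, we use Scholze's theorem over the totally real field $F_0$, which rests on Arthur's classification; see \cite[Remark V.4.6]{Sch15}. In all other cases we use only the CM case.
\end{Rem}

The theorem shows that the unramified Hecke eigenvalues of a torsion class determine its supercuspidal support at ramified places. For CM fields and split residue characteristic, the next statement is \cite[Corollary 1.8]{Hev26}.

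\begin{Cor}\label{finite}
In the situation of Theorem \ref{main}, let $v\in\Sb\setminus\Sa$ and fix the level $K^v$ away from $v$. Let $\phi$ be a system of Hecke eigenvalues away from $\Sb$ occurring in
\[
H(K^v)=\varinjlim_{K_v}H^*(X_{K^vK_v},\Flb),
\]
and let $\overline{\rho}_\phi:G_F\to\GL_n(\Flb)$ be the semisimple representation that the theorem attaches to it. The generalised eigenspace $H(K^v)_\phi$ has finite length as a representation of $\GL_n(F_v)$. Each of its irreducible constituents has the supercuspidal support attached by Vign\'eras \cite{Vig01} to $(\overline{\rho}_\phi|_{G_{F_v}})^{\mathrm{ss}}$, in the Tate normalisation.
\end{Cor}

\begin{proof}
Let $\tau$ be an irreducible subquotient, and choose a small pro-$p$ subgroup $K_v$ with $\tau^{K_v}\neq0$, where $v\mid p$. Since taking $K_v$-invariants is exact, some $\Flb$-point of $\mathbf{T}^{\Sa}(K^vK_v,1)$ extends both $\phi$ and the character of $\mathfrak{Z}_v$ on $\tau$. Evaluating $D|_{G_{F_v}}=\cD_v$ at this point gives the second claim. Only finitely many irreducible representations have a given supercuspidal support, so one $K_v$ works for all $\tau$. The length is then at most $\dim H^*(X_{K^vK_v},\Flb)$.
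\end{proof}

The proof of Theorem \ref{main} uses the functoriality of Treumann--Venkatesh \cite{TV16}, which has a precursor in work of Ash \cite{Ash03}. If a group has an automorphism of order $\ell$, Smith theory transfers mod $\ell$ eigensystems to it from the fixed subgroup. The existence of $D$ comes from combining this principle with Scholze's theorem. Our main concern is the local statement, which we reach in three steps.
\begin{enumerate}
\item For a cyclic extension $E/F$ of degree $\ell$, Smith theory gives base change from $F$ to $E$ and, if $\zeta_\ell\in F$, automorphic induction from $E$ to $F$. We compute the effect of both transfers on the determinants $\cD_v$, at every level, at the places that split in $E$.
\item Automorphic induction produces a determinant of dimension $n\ell$. We split off a factor of dimension $n$ by twisting with a character, an idea that goes back to \cite{HLTT16} and \cite[\S V.3]{Sch15} and is used locally in \cite{Hev26}. Lemma \ref{key} does this with a single twist, which keeps the nilpotent ideal under control. The theorem follows at the places of degree one over $F_0$.
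\item Given any other place $v$, we construct an $\ell$-tower $F'/F$ that is also an $\ell$-tower over a CM field $F_0'$, together with a place above $v$ of degree one over both $F$ and $F_0'$. We then apply base change to $F'$, followed by step (2).
\end{enumerate}
Feng \cite{Fen23} has proved in general that Smith-theoretic transfer is compatible with the Fargues--Scholze correspondence. Because of step (3) we need only the two elementary cases in \S\ref{brauer}.

\subsection{An application to automorphic representations}
For eigensystems of characteristic $0$ the splitting hypothesis can be removed. This gives a mod $\ell$ version, over the fields above, of the theorem of Harris--Lan--Taylor--Thorne, Scholze and Varma \cite{HLTT16,Sch15,Var24}.

\begin{Th}\label{char0}
Let $F/F_0$ be an $\ell$-tower of kind (a) or (b), let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$, and fix $\iota:\overline{\Q}_\ell\cong\mathbf{C}$. There is a continuous semisimple representation $\overline{r}_\iota(\pi):G_F\to\GL_n(\Flb)$ such that, for every finite place $v\nmid\ell$, the semisimplification of $\overline{r}_\iota(\pi)|_{W_{F_v}}$ is the semisimplified reduction of $\mathrm{rec}^T_{F_v}(\iota^{-1}\pi_v)^{\mathrm{ss}}$.
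\end{Th}

\section*{Notation and Conventions}

A subgroup $K\leq\GL_n(\A_F^\infty)$ is \emph{good} if it is a neat compact open subgroup of the form $\prod_vK_v$. For a set of primes $\Sigma$, it is \emph{$\Sigma$-good} if moreover $K_v$ is a maximal compact subgroup for all $v$ not above $\Sigma$. Conjugating $K$ does not change any of our statements. We write $G_{F,\Sigma}$ for the Galois group of the maximal extension of $F$ unramified at the finite places not above $\Sigma$. A place $w$ of $F$ has \emph{degree one} over a subfield if that subfield is dense in $F_w$.

Determinants are those of Chenevier \cite{Che14}. Those of profinite groups are continuous and take values in finite commutative $\Fl$-algebras $B$. We write $P_{D,g}$ for the characteristic polynomial of $g$. Its \emph{residual roots} are the roots of its images under the homomorphisms $B\to\Flb$. We use the following facts from \cite[\S\S1--2]{Che14}.
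\begin{enumerate}
\item[(D1)] A determinant $D$ of a group $\Gamma$ is determined by the $P_{D,g}$, and descends uniquely to the subring generated by their coefficients.
\item[(D2)] One has $D(1+xy)=D(1+yx)$. The two-sided ideal $\ker D$ consists of the $x$ with $D(1+xy)=1$ for all commutative $B$-algebras $B'$ and all $y\in B'[\Gamma]$.
\item[(D3)] For profinite $\Gamma$, the ring $B[\Gamma]/\ker D$ is a quotient of the group ring of a finite continuous quotient of $\Gamma$. Its elements satisfy their characteristic polynomials.
\item[(D4)] Over a local ring, a determinant on a finite product of algebras is a product of determinants on the factors. Over $\Flb$, every determinant comes from a unique semisimple representation.
\end{enumerate}

An ideal $I$ is \emph{small} if $I^N=0$ for an $N$ that is bounded in terms of the ranks and the degrees of the number fields under discussion. Images of small ideals generate small ideals, and their intersections with subrings are small. A sum of a bounded number of small ideals is small, and so is an ideal that is small modulo a small ideal. All ranks and degrees in the proof of Theorem \ref{main} will be bounded in terms of $n$ and $[F:\Q]$.

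\section{Hecke algebras and determinants in characteristic $\ell$}

\subsection{The Brauer homomorphism}\label{brauer}
For a locally profinite group $G$ and a compact open subgroup $K$, let $\cH(G,K)$ be the Hecke algebra with $\Fl$-coefficients. It acts on the $K$-invariants of a smooth $\Fl$-representation by $h\cdot x=\sum_{g\in G/K}h(g)gx$. For a $p$-adic reductive group, the Bernstein centre acts on these invariants through a homomorphism $t_K$ to the centre of $\cH(G,K)$; see \cite[Lemma 2.1]{Hev26}.

Let $\sigma$ be an automorphism of $G$ of order $\ell$ with fixed subgroup $H$. Let $\tK\leq G$ be a $\sigma$-stable compact open subgroup and put $K=\tK\cap H$. As in \cite[\S4]{TV16}, we call $\tK$ \emph{plain} if $(G/\tK)^\sigma=H/K$. In that case, for any finitely supported $\sigma$-invariant function $f$ from $G/\tK$ to an $\Fl$-vector space,
\begin{equation}\label{sum}
\sum_{g\in G/\tK}f(g)=\sum_{g\in H/K}f(g).
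\end{equation}
Applying this to the convolution product shows that restriction of functions is a ring homomorphism
\[
\Br:\cH(G,\tK)^\sigma\to\cH(H,K).
\]
It kills the traces $\sum_j\sigma^j(h)$.

\begin{Lemma}\label{levi}
Let $p\neq\ell$ and let $L/\Q_p$ be a finite extension containing a primitive $\ell$-th root of unity $\zeta$. Let $\sigma$ be conjugation by $\alpha=\mathrm{diag}(1_n,\zeta1_n,\dots,\zeta^{\ell-1}1_n)$ on $G=\GL_{n\ell}(L)$, so that $H=\GL_n(L)^\ell$. Let $\tK$ be $\GL_{n\ell}(\mathcal{O}_L)$ or one of its principal congruence subgroups. Then $\tK$ is plain, the image of $t_{\tK}$ is fixed by $\sigma$, and
\[
\Br\circ t_{\tK}\circ\Phi_{L,n\ell}=t_K\circ\Phi_{L,n}^{\otimes\ell}\circ s,
\]
where $s$ is pullback along the map $(D_1,\dots,D_\ell)\mapsto D_1\cdots D_\ell$ on determinants.
\end{Lemma}

\begin{proof}
If $\tK$ is maximal, the fixed cosets are the $\alpha$-stable lattices. As $\ell\in\mathcal{O}_L^\times$, each is the sum of its intersections with the eigenspaces of $\alpha$, so they form one $H$-orbit. Otherwise $\tK$ is pro-$p$, and plainness follows from the vanishing of $H^1(\langle\sigma\rangle,\tK)$. The action of $\sigma$ on $\cH(G,\tK)$ is conjugation by the unit $[\alpha\tK]$, so it fixes the centre.

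Let $P$ be the standard parabolic subgroup with Levi factor $H$. By \cite[Theorem 2.16]{Hev26}, there is a homomorphism $I$ from the Bernstein centre of $G$ to that of $H$ such that $z$ acts on the unnormalised induction $\mathrm{Ind}_P^G\tau$ through the action of $I(z)$ on $\tau$. Take $\tau=\text{c-Ind}_K^H\Fl$, with canonical generator $x$. The image of $P\cap\tK$ in $H$ is $K$. Hence there is a $\tK$-invariant $f\in\mathrm{Ind}_P^G\tau$, supported on $P\tK$, with $f(1)=x$. It satisfies $f\circ\sigma=f$. For $h=t_{\tK}(z)$, formula \eqref{sum} gives
\[
I(z)x=(zf)(1)=\sum_{g\in G/\tK}h(g)f(g)=\sum_{g\in H/K}h(g)gx=\Br(h)\cdot x.
\]
Thus $\Br\circ t_{\tK}=t_K\circ I$. By \cite[Lemma 2.18]{Hev26}, $\Phi$ intertwines $I$ with the map sending $(D_i)$ to a product of Tate twists of the $D_i$. These twists are trivial modulo $\ell$ because $\zeta\in L$.
\end{proof}

\begin{Lemma}\label{norm}
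Let $\sigma$ permute the factors of $G=H^\ell$ cyclically and let $\tK=K^\ell$. Then $\tK$ is plain. On any commutative $\sigma$-stable subring of $\cH(G,\tK)=\cH(H,K)^{\otimes\ell}$, the map
\[
h\mapsto\Br\big(h\cdot\sigma(h)\cdots\sigma^{\ell-1}(h)\big)
\]
is a ring homomorphism. It sends $1\otimes\dots\otimes h_0\otimes\dots\otimes1$ to $h_0$.
\end{Lemma}

\begin{proof}
Plainness is clear. The map $h\mapsto\prod_j\sigma^j(h)$ is multiplicative. It is additive modulo traces, since $\sigma$ permutes the mixed terms of $\prod_j\sigma^j(h+h')$ freely. Finally, $\Br(h_0^{\otimes\ell})(g)=h_0(g)^\ell=h_0(g)$.
\end{proof}

\subsection{The key lemmas}
Let $r\neq\ell$ be an odd prime and let $\Gamma$ be a profinite group. Call a determinant of $\Gamma$ \emph{$r$-free} if it factors through a finite quotient of order prime to $r$.

\begin{Lemma}\label{rfree}
A determinant $D$ is $r$-free if and only if all residual roots of all the $P_{D,g}$ have order prime to $r$.
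\end{Lemma}

\begin{proof}
The forward implication follows from (D4). Conversely, suppose that $g$ has order $r$ in $B[\Gamma]/\ker D$. Its residual roots are then $r$-th roots of unity, so they all equal $1$. By (D3), $g-1$ is nilpotent in this ring. Hence $g$ has $\ell$-power order there, a contradiction.
\end{proof}

In the next two lemmas, $k$ is a finite field of characteristic $\ell$ containing $\mu_r$, and determinants take values in a finite $k$-algebra $B$.

\begin{Lemma}\label{key}
Let $\psi=(\psi_1,\dots,\psi_d):\Gamma\to\mu_r^d$ be a continuous surjective homomorphism, and let $D,D'$ be determinants of $\Gamma$ of dimension $nd$. Assume that $D$ is $r$-free, and that for each $g\in\Gamma$ there are monic $P_1,\dots,P_d\in B[X]$ of degree $n$ with
\[
P_{D,g}(X)=\prod_iP_i(X),\qquad P_{D',g}(X)=\prod_i\psi_i(g)^nP_i\big(\psi_i(g)^{-1}X\big).
\]
Then $D'=\prod_iD_i\otimes\psi_i$ for $r$-free determinants $D_i$ of dimension $n$. The $D_i$ factor through every quotient of $\Gamma$ through which $D'$ and $\psi$ both factor.
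\end{Lemma}

\begin{proof}
We may assume that $B$ is local and $\Gamma$ is finite. Let $\Gamma_0=\ker\psi$ and let $\Delta$ be a Sylow $r$-subgroup of $\Gamma$. Then $\Gamma=\Gamma_0\Delta$, and $D=D'$ on $\Gamma_0$ by (D1). Since $D$ is $r$-free, $\delta-1\in\ker D$ for $\delta\in\Delta$. The hypothesis then shows that $P_{D',\delta}$ is residually $\prod_i(X-\psi_i(\delta))^n$. So the residual representation of $D'|_\Delta$ is $\bigoplus_i\psi_i^{\oplus n}$.

Put $R=B[\Gamma]/\ker D'$, and let $e_i\in R$ be the image of the central idempotent of $k[\Delta]$ attached to $\psi_i$. The idempotent $1-\sum_ie_i$ has residual characteristic polynomial $X^{nd}$. By (D3) it is nilpotent, hence zero. Therefore
\[
\delta=\sum_i\psi_i(\delta)e_i\quad\text{in $R$, for all }\delta\in\Delta.
\]

We claim that $e_iRe_j=0$ for $i\neq j$. For $x\in B[\Gamma_0]$ put
\[
x_{ij}=\frac{1}{|\Delta|}\sum_{\delta\in\Delta}\psi_i(\delta)^{-1}\psi_j(\delta)\,\delta x\delta^{-1}\in B[\Gamma_0].
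\]
As $r$ is odd, the characters $\psi_a\psi_b^{-1}$ of $\Delta$ with $a\neq b$ are non-trivial and pairwise distinct. It follows that $x_{ij}$ maps to $e_ixe_j$ in $R$, and also that $x_{ij}\in\ker D$. Because $\Gamma=\Gamma_0\Delta$, every element of $e_iRe_j$ is the image of some $x_{ij}$.

Now let $B'$ be a commutative $B$-algebra and $y\in R\otimes_BB'$. By the previous sentence with $i$ and $j$ exchanged, $e_jye_i$ is the image of some $y'\in B'[\Gamma_0]$. Using (D2) and the equality $D=D'$ on $\Gamma_0$, we find
\[
D'(1+e_ixe_jy)=D'(1+e_ixe_j\cdot e_jye_i)=D'(1+x_{ij}y')=D(1+x_{ij}y')=1.
\]
Hence $x_{ij}\in\ker D'$, which proves the claim.

Thus $R=\prod_ie_iR$. By (D4), $D'=\prod_iD_i'$ with $D_i'$ a determinant on $e_iR$, of dimension $n$ by the description of the residual representation. Set $D_i=D_i'\otimes\psi_i^{-1}$. It factors through the homomorphism $\Gamma\to(e_iR)^\times$, $g\mapsto\psi_i(g)^{-1}e_ig$. This homomorphism is trivial on $\Delta$, which gives both remaining assertions.
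\end{proof}

\begin{Lemma}\label{separate}
Let $\psi_1,\dots,\psi_d:\Gamma\to\mu_r$ be distinct characters that factor through a common quotient of order $r$. If $D_i$ and $D_i'$ are $r$-free determinants with $\prod_iD_i\otimes\psi_i=\prod_iD_i'\otimes\psi_i$, then $D_i=D_i'$ for all $i$.
\end{Lemma}

\begin{proof}
We may assume that $B$ is local. Let $g\in\Gamma$. Multiplying $g$ by an element of a Sylow pro-$r$ subgroup changes none of the $P_{D_i,g}$ and $P_{D_i',g}$. So we may assume that $g$ generates the quotient of order $r$, and then the $\psi_i(g)$ are distinct. Every residual root of $P_{D_i\otimes\psi_i,g}$ or $P_{D_i'\otimes\psi_i,g}$ has $r$-primary part $\psi_i(g)$. By the uniqueness in Hensel's lemma these two polynomials are equal. We conclude by (D1).
\end{proof}

\section{Preliminaries on the cohomology of locally symmetric spaces}

\subsection{Cohomology and Hecke actions}
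Let $\mathbf{G}=\Res_{F/\Q}\GL_n$ and $X^{\mathbf{G}}=\mathbf{G}(\R)/K_\infty\R_{>0}$, with $K_\infty$ maximal compact. Put
\[
\mathfrak{X}^{\mathbf{G}}=\mathbf{G}(\Q)\backslash\big(X^{\mathbf{G}}\times\mathbf{G}(\A^\infty)\big),
\]
where $\mathbf{G}(\A^\infty)$ has the discrete topology. For good $K$, the map $\mathfrak{X}^{\mathbf{G}}\to X_K=\mathfrak{X}^{\mathbf{G}}/K$ is a covering with group $K$. The singular simplices of $X_K$ are therefore the $K$-orbits $sK$ of singular simplices of $\mathfrak{X}^{\mathbf{G}}$. A Hecke operator $h$ acts on chains by
\[
sK\mapsto\sum_{gK}h(g)\,sgK,
\]
and on cochains by duality. The complex $\varinjlim_KC^\bullet(X_K,\Fl)$ consists of smooth representations of $\mathbf{G}(\A^\infty)$, and its $K$-invariants are $C^\bullet(X_K,\Fl)$. In particular the Bernstein centres act on cochains, compatibly with change of level.

For a set $\cV$ of finite places prime to $\ell$, let $A^{\cV}(K)$ be the subring of $\mathrm{End}\,H^*(X_K,\Fl)$ generated by the images of the $\Rps_{F_v,n}$ with $v\in\cV$. We omit $\cV$ when it consists of all such places. These are finite commutative rings, and $\cD_v$ takes values in $A^{\cV}(K)$ for $v\in\cV$.

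\begin{Lemma}\label{level}
Let $K$ be a good subgroup.
\begin{enumerate}
\item If $K'\leq K$ is a good normal subgroup, there are a small ideal $I$ and a homomorphism $A(K')\to A(K)/I$ carrying each $\cD_v$ to $\cD_v$.
\item Let $k$ be a finite extension of $\Fl$ and let $\chi:G_F\to k^\times$ have odd prime order $r$. Let $K_\chi=\prod_v\ker(\chi_v\circ\det|_{K_v})$. There is a homomorphism $A(K_\chi)\to A(K)\otimes k$ carrying each $\cD_v$ to $\cD_v\otimes\chi_v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By the Hochschild--Serre spectral sequence, any product of $\dim X_K+1$ elements of $\bigotimes_v\Rps_{F_v,n}$ that kill $H^*(X_{K'},\Fl)$ kills $H^*(X_K,\Fl)$.

(2) View $\chi$ as a Hecke character. Having odd order, it is trivial at infinity, so $\chi\circ\det$ is a locally constant function on $X_{K_\chi}$. Multiplication by this function identifies $\varinjlim_KC^\bullet(X_K,k)$ with its twist by $\chi\circ\det$. The maps $\Phi_{F_v,n}$ commute with twisting by the Teichm\"uller lift of $\chi_v$. Indeed, the Bernstein centre is reduced and $\ell$-torsion free, so this can be checked on $\overline{\Q}_\ell$-points. We obtain an automorphism of $A(K_\chi)\otimes k$ carrying $\cD_v$ to $\cD_v\otimes\chi_v$. Finally, $[K:K_\chi]$ is a power of $r$. So $H^*(X_K,\Fl)$ embeds in $H^*(X_{K_\chi},\Fl)$, and $A(K)$ is a quotient of $A(K_\chi)$.
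\end{proof}

\subsection{Smith theory}
Let $E/F$ be a cyclic extension of degree $\ell$ of arbitrary number fields. Let $\cV$ be the set of finite places of $F$ that are prime to $\ell$ and split in $E$, and let $\cW$ be the set of places of $E$ above $\cV$. We use two groups $\mathbf{G}$, each with an automorphism $\sigma$ of order $\ell$ and fixed subgroup $\mathbf{H}$.
\begin{enumerate}
\item[(AI)] Assume $\zeta_\ell\in F$ and write $E=F(\alpha)$ with $\alpha^\ell\in F$. Let $\mathbf{G}\cong\Res_{F/\Q}\GL_{n\ell}$ be the group of $F$-linear automorphisms of $E^n$, and let $\sigma$ be conjugation by $\alpha$. Then $\mathbf{H}=\Res_{E/\Q}\GL_n$.
\item[(BC)] Let $\mathbf{G}=\Res_{E/\Q}\GL_n$, and let $\sigma$ generate $\mathrm{Gal}(E/F)$. Then $\mathbf{H}=\Res_{F/\Q}\GL_n$.
\end{enumerate}
We write $G_{\cV}$ for the factor of $\mathbf{G}(\A^\infty)$ at the places in or above $\cV$. The next result is the transfer theorem of \cite[\S5]{TV16}, adapted to these groups and stated for ideals rather than eigensystems.

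\begin{Prop}\label{smith}
Let $\tK\leq\mathbf{G}(\A^\infty)$ be a $\sigma$-stable good subgroup with $\tK_{\cV}$ plain. Put $K=\tK\cap\mathbf{H}(\A^\infty)$ and $d=\dim X_{\tK}$. Let $\mathfrak{a}\subset\cH(G_{\cV},\tK_{\cV})^\sigma$ be the annihilator of $H^*(X_{\tK},\Fl)$. Then $\Br(\mathfrak{a})^{d+1}$ annihilates $H^*(X_K,\Fl)$.
\end{Prop}

\begin{proof}
Write $X=X_{\tK}$. We first show that $X_K$ is a union of components of $X^\sigma$. Take the Cartan involution of $\mathbf{G}(\R)$ defined by the positive definite form $\mathrm{Tr}\sum_ix_i\overline{y}_i$ on $(E\otimes_\Q\R)^n$. It commutes with $\sigma$; in case (AI) this is because $\alpha\overline{\alpha}\in F\otimes_\Q\R$. So $\sigma$ acts on $X^{\mathbf{G}}$ and on $X$, and the Cartan decomposition gives $(X^{\mathbf{G}})^\sigma=X^{\mathbf{H}}$.

Suppose that two points of $X^{\mathbf{H}}\times\mathbf{H}(\A^\infty)$ satisfy $(x',h')=(\gamma x,\gamma hu)$ with $\gamma\in\mathbf{G}(\Q)$ and $u\in\tK$. Applying $\sigma$, we see that $\gamma^{-1}\sigma(\gamma)$ fixes $x$ and lies in $h\tK h^{-1}$. It is trivial by neatness. Hence $\gamma\in\mathbf{H}(\Q)$ and $u\in K$, and $X_K\to X^\sigma$ is injective. A path in $X^\sigma$ starting at the image of $(x,h)$ lifts uniquely to a path in $X^{\mathbf{G}}\times\{h\}$ starting at $(x,h)$, and by uniqueness the lift is fixed by $\sigma$. So $X_K$ maps homeomorphically onto a union of components of $X^\sigma$.

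Let $C=C_\bullet(X,\Fl)$. Put $\rho_0=\sigma-1$ and $\rho_1=(\sigma-1)^{\ell-1}=\sum_j\sigma^j$, and let $Z_j$ be the kernel of $\rho_j$ on $C$. The complexes $Z_j$ and $\rho_jC$ are stable under the $\sigma$-invariant Hecke operators. Since $\sigma$ permutes freely the simplices not contained in $X^\sigma$, there is a decomposition of complexes of vector spaces
\begin{equation}\label{dec}
Z_j=\rho_{1-j}C\oplus C_\bullet(X^\sigma,\Fl).
\end{equation}
Thus the Hecke-equivariant maps $H_i(\rho_jC)\to H_i(Z_{1-j})$ are injective. We also have Hecke-equivariant exact sequences
\[
H_{i+1}(\rho_jC)\to H_i(Z_j)\to H_i(C).
\]
The manifold $X$ has a $\sigma$-equivariant triangulation \cite{Ill78}. So $C$ is equivariantly chain homotopy equivalent to a complex in degrees at most $d$, and $H_i(Z_j)=0$ for $i>d$. By descending induction on $i$, the ideal $\mathfrak{a}^{d+1-i}$ kills $H_i(Z_j)$. By \eqref{dec}, $\mathfrak{a}^{d+1}$ then kills the homology of $Z_0/\rho_1C\cong C_\bullet(X^\sigma,\Fl)$.

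The map $C_\bullet(X_K,\Fl)\to Z_0/\rho_1C$ is injective on homology by the first part of the proof. It remains to check that it intertwines $\Br(h)$ with $h$. Let $s$ be a simplex of $\mathfrak{X}^{\mathbf{H}}$. In $\sum_{g\tK}h(g)\,sg\tK$, the cosets not fixed by $\sigma$ form free orbits and contribute an element of $\rho_1C$. By plainness, the fixed cosets contribute the image of $sK$ under $\Br(h)$.
\end{proof}

\begin{Prop}\label{transfer}
Let $\Sigma$ be a finite set of primes containing $\ell$ and the primes ramified in $E$.
\begin{enumerate}
\item Assume $\zeta_\ell\in F$. For every $\Sigma$-good $K\leq\GL_n(\A_E^\infty)$ there are a $\Sigma$-good $\tK\leq\GL_{n\ell}(\A_F^\infty)$, a small ideal $I$, and a homomorphism $A^{\cV}(\tK)\to A(K)/I$ carrying $\cD_v$ to $\prod_{w\mid v}\cD_w$ for all $v\in\cV$.
\item For every $\Sigma$-good $K\leq\GL_n(\A_F^\infty)$ there are a $\Sigma$-good $\tK\leq\GL_n(\A_E^\infty)$, a small ideal $I$, and a homomorphism $A^{\cW}(\tK)\to A(K)/I$ carrying $\cD_w$ to $\cD_v$ for all $w\in\cW$, where $v$ is the place below $w$.
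\end{enumerate}
\end{Prop}

\begin{proof}
After conjugating $K$ and applying Lemma \ref{level}(1), we may assume that $K$ is the principal congruence subgroup of level $c$, where $c$ is a large power of the product of the primes in $\Sigma$. Use (AI) for (1) and (BC) for (2). Let $K(c)\leq\mathbf{G}(\A^\infty)$ be the principal congruence subgroup of level $c$ for the lattice $\mathcal{O}_E^n$, and set $\tK=\bigcap_j\sigma^jK(c)$. This is a $\sigma$-stable good subgroup with $\tK\cap\mathbf{H}(\A^\infty)=K$.

In case (BC) we have $\tK=K(c)$. In case (AI) we have $\tK_v=K(c)_v$ whenever $v$ is unramified in $E$, since then $\alpha\in F_v^\times(\mathcal{O}_E\otimes\mathcal{O}_{F_v})^\times$. So $\tK$ is $\Sigma$-good in both cases. At the places in $\cV$ we are in the situation of Lemma \ref{levi} or Lemma \ref{norm}, respectively, and in particular $\tK_{\cV}$ is plain.

Let $\mathcal{R}\subset\cH(G_{\cV},\tK_{\cV})$ be the commutative subring generated by the images of the rings $\Rps$. Let $\mathfrak{b}\subset\mathcal{R}$ be the annihilator of $H^*(X_{\tK},\Fl)$, so that $\mathcal{R}/\mathfrak{b}$ is the source of the desired homomorphism. Define $\eta:\mathcal{R}\to A(K)$ by $\Br$ in case (AI), and by $h\mapsto\Br(\prod_j\sigma^j(h))$ in case (BC). By the two lemmas, $\eta$ is a ring homomorphism with the stated effect on determinants. In both cases $\eta(\mathfrak{b})$ lies in the image of $\Br(\mathfrak{a})$. It therefore generates a small ideal by Proposition \ref{smith}.
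\end{proof}

\subsection{Automorphic Galois determinants}
We call $F_0$ a \emph{base field} if it is totally real, or CM and contains an imaginary quadratic field. Given a finite set of primes $\Sigma$ containing $\ell$, call a prime $p\neq\ell$ \emph{admissible for $(F_0,\Sigma)$} if $p\notin\Sigma$ or $p$ splits in an imaginary quadratic subfield of $F_0$. A finite place of an extension of $F_0$ is admissible if its residue characteristic is.

\begin{Th}[Scholze, Hevesi]\label{input}
Let $F_0$ be a base field, and let $\Sigma$ contain $\ell$ and the primes ramified in $F_0$. For every $\Sigma$-good $K\leq\GL_n(\A_{F_0}^\infty)$ there are a small ideal $I$ and an $n$-dimensional determinant $D:G_{F_0,\Sigma}\to A(K)/I$ with $D|_{G_{F_{0,v}}}=\cD_v$ at every admissible place $v$.
\end{Th}

\begin{proof}
In the CM case apply \cite[Theorem 1.6]{Hev26}, taking for $\Sb$ the places above $\Sigma$ and for $\Sa$ the places that are not admissible. In the totally real case the admissible places are those not above $\Sigma$, and we apply \cite[Theorem V.4.1]{Sch15} in each degree. As explained in \cite[\S4.1]{Hev26}, the condition on Frobenius elements in that theorem is equivalent to $D|_{G_{F_{0,v}}}=\cD_v$. In both cases, (D1) and the Chebotarev density theorem show that the product over maximal ideals, or over degrees, descends to a quotient of $A^{\cV}(K)$ by a small ideal, where $\cV$ is the set of admissible places. We extend scalars to $A(K)$.
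\end{proof}

\section{Local-global compatibility}

\subsection{Places of degree one}

\begin{Prop}\label{degone}
Let $F_0$ be a base field containing $\zeta_\ell$, let $F/F_0$ be an $\ell$-tower, and let $\Sigma$ contain $\ell$ and the primes ramified in $F$. For every $\Sigma$-good $K\leq\GL_n(\A_F^\infty)$ there are a small ideal $I$ and an $n$-dimensional determinant $D:G_{F,\Sigma}\to A(K)/I$ with $D|_{G_{F_v}}=\cD_v$ at every admissible place $v$ of degree one over $F_0$.
\end{Prop}

\begin{proof}
We use induction on the length of the tower, starting from Theorem \ref{input}. Assume the result for $F$, for all $n$ and $\Sigma$. Let $E/F$ be cyclic of degree $\ell$, let $\Sigma$ be as in the statement for $E$, and let $K\leq\GL_n(\A_E^\infty)$ be $\Sigma$-good. Write $A=A(K)$, and let $\mathcal{P}$ be the set of admissible places of $E$ of degree one over $F_0$. It has density one and is contained in $\cW$.

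\medskip
\emph{Step 1: determinants of dimension $n\ell$.} Apply the induction hypothesis to the subgroup $\tK$ of Proposition \ref{transfer}(1), and restrict the resulting determinant to $G_E$. By Chebotarev and (D1), the restriction is defined over the image of $A^{\cV}(\tK)$. Pushing it forward, we obtain a determinant $\tD$ of $G_{E,\Sigma}$, with values in $A$ modulo a small ideal, such that
\begin{equation}\label{untwisted}
\tD|_{G_{E_w}}=\prod_{\tau\in\mathrm{Gal}(E/F)}\cD_{\tau w}\qquad(w\in\mathcal{P}).
\end{equation}
Here $E_w$ and $E_{\tau w}$ are identified with the completion of $F$ below them.

Let $\chi:G_E\to k^\times$ be a character of prime order $r>\max(\ell,|A|^{n\ell})$, with $k/\Fl$ finite. Write $\psi_\tau$ for its conjugates, indexed so that $\psi_\tau|_{G_{E_w}}=\chi_{\tau w}$ for $w\in\cW$. In particular $\psi_1=\chi$. Let $\Sigma_\chi$ be the set of primes below the places where $\chi$ ramifies. Call $\chi$ \emph{suitable} if $\Sigma_\chi\cap\Sigma=\emptyset$ and $\psi=(\psi_\tau):G_E\to\mu_r^\ell$ is surjective. Call $w\in\mathcal{P}$ \emph{$\chi$-generic} if it is not above $\Sigma_\chi$ and the $\psi_\tau(\mathrm{Frob}_w)$ are distinct.

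For every such prime $r$ there are suitable characters of order $r$ with $\Sigma_\chi$ disjoint from a given finite set, and for which the places in a given finite subset of $\mathcal{P}$ are generic. Indeed, by the Grunwald--Wang theorem \cite[Chapter X, Theorem 5]{AT61} we may prescribe $\chi$ at finitely many places. To make $\psi$ surjective, choose one more place of $F$ that splits in $E$, and require $\chi$ to be unramified at all places above it and non-trivial at exactly one of them.

Let $\chi$ be suitable. Construct $\tD$ at level $K_\chi$, using $\Sigma\cup\Sigma_\chi$, and push it forward by Lemma \ref{level}(2). We obtain a determinant $\tD_\chi$ of $G_{E,\Sigma\cup\Sigma_\chi}$, with values in $A\otimes k$ modulo a small ideal, such that
\begin{equation}\label{twisted}
\tD_\chi|_{G_{E_w}}=\prod_\tau\cD_{\tau w}\otimes\psi_\tau\qquad(w\in\mathcal{P}\text{ not above }\Sigma_\chi).
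\end{equation}
The bound on the exponent of this ideal does not depend on $\chi$.

\medskip
\emph{Step 2: splitting off a factor.} By Lemma \ref{rfree} and the size of $r$, every determinant of dimension at most $n\ell$ with values in a quotient of $A$ is $r$-free. This applies to $\tD$ and to all the $\cD_w$. Let $B$ be a quotient of $A\otimes k$ by a small ideal over which both $\tD$ and $\tD_\chi$ are defined. By \eqref{untwisted}, \eqref{twisted} and Chebotarev, this pair satisfies the hypotheses of Lemma \ref{key}. Hence
\[
\tD_\chi=\prod_\tau D_{\chi,\tau}\otimes\psi_\tau
\]
for $r$-free $n$-dimensional determinants $D_{\chi,\tau}$ of $G_{E,\Sigma\cup\Sigma_\chi}$. Put $D_\chi=D_{\chi,1}$. Comparing with \eqref{twisted} and applying Lemma \ref{separate} to $G_{E_w}$, we find
\begin{equation}\label{generic}
D_\chi|_{G_{E_w}}=\cD_w\qquad\text{for every $\chi$-generic }w.
\end{equation}

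Since $D_\chi$ factors through a group of order prime to $r$, every element of that group is the Frobenius of a $\chi$-generic place. By \eqref{generic} and (D1), $D_\chi$ is therefore defined over $A/J_\chi$, where $J_\chi=\ker(A\to B)$ is a small ideal.

\medskip
\emph{Step 3: independence of $\chi$.} Let $\chi,\chi'$ be suitable characters of distinct orders $r,r'$. Both $D_\chi$ and $D_{\chi'}$ take values in quotients of $A$, so they factor through a common finite quotient of order prime to $rr'$. Every element of this quotient is the Frobenius of a place that is generic for both $\chi$ and $\chi'$. By \eqref{generic},
\begin{equation}\label{indep}
D_\chi\equiv D_{\chi'}\pmod{J_\chi+J_{\chi'}}.
\end{equation}

Fix such a pair with $\Sigma_\chi\cap\Sigma_{\chi'}=\emptyset$. Put $J=J_\chi+J_{\chi'}$ and $D=D_\chi\bmod J$. By \eqref{indep}, $D$ factors through $G_{E,\Sigma}$. Let $I\supset J$ be the smallest ideal modulo which $D|_{G_{E_w}}=\cD_w$ for all $w\in\mathcal{P}$. It is generated over $J$ by differences of coefficients of characteristic polynomials. As $A$ is finite, the places in some finite set $T\subset\mathcal{P}$ already generate it.

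Choose a suitable $\chi''$, of order different from $r$, for which every place of $T$ is generic. Then \eqref{generic} for $\chi''$ and \eqref{indep} for $(\chi,\chi'')$ give $I\subset J+J_{\chi''}$. Hence $I$ is small.
\end{proof}

\subsection{Moving a place}

\begin{Lemma}\label{move}
Let $F/F_0$ and $\Sigma$ be as in Theorem \ref{main}. Let $T$ be a finite set of finite places of $F$ with distinct residue characteristics, all different from $\ell$. In case (b), assume that they are admissible for $(F_0,\Sigma)$. Then there are an $\ell$-tower $F'/F$ of degree at most $2[F:F_0]$ and a CM base field $F_0'\subset F'$ containing $\zeta_\ell$ with the following properties.
\begin{enumerate}
\item $F'/F_0'$ is an $\ell$-tower.
\item Above each $v\in T$ there is a place $v'$ of $F'$ of degree one over both $F$ and $F_0'$.
\item Each $v'$ is admissible for $(F_0',\Sigma')$, where $\Sigma'$ is the union of $\Sigma$ and the set of primes ramified in $F'$.
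\end{enumerate}
\end{Lemma}

\begin{proof}
Write $[F:F_0]=\ell^s$, and let $M_0$ be the maximal totally real subfield of $F_0$. Let $v\in T$ have residue characteristic $p$. Completing the tower at $v$ gives fields $L_0\subset\dots\subset L_s=F_v$, where each step is cyclic of degree $1$ or $\ell$. Let $L_0^+$ be the closure of $M_0$ in $L_0$. We define a chain $L_0^+\subset\dots\subset L_s^+$ in $F_v$, with steps of the same kind, such that $L_0L_s^+=F_v$.
\begin{itemize}
\item In case (a), or if $p\in\Sigma$ in case (b), we have $L_0^+=L_0$. We take $L_i^+=L_i$.
\item If $p\notin\Sigma$ in case (b), the $L_i$ are unramified of odd degree over $L_0$. We take for $L_i^+$ the unramified extension of $L_0^+$ of degree $[L_i:L_0]$.
\end{itemize}

Fix a place $u$ of $M_0$ whose residue characteristic is congruent to $1$ modulo $\ell$, is not in $\Sigma$, and does not lie below $T$. The Grunwald--Wang theorem has no exceptional case in prime degree. Using it, we construct successively cyclic extensions $M_i/M_{i-1}$ of degree $\ell$, for $1\leq i\leq s$, with the following local behaviour.
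\begin{itemize}
\item $M_i$ is totally real, and $M_i/M_0$ is totally ramified at $u$.
\item For $v\in T$, the embedding $M_{i-1}\to L_{i-1}^+$ extends to an embedding $M_i\to L_i^+$ with dense image.
\item All other places of $M_{i-1}$ above the residue characteristics of $T$ split in $M_i$.
\end{itemize}
Since $u$ is unramified in $F$, the algebra $FM_s=F\otimes_{M_0}M_s$ is a field. For $v\in T$, the two embeddings into $F_v$ therefore combine to an embedding $FM_s\to F_v$. Under it, $F_0M_s$ has dense image.

In case (b), take $F_0'=F_0M_s$ and $F'=FM_s$. If $p\notin\Sigma$ lies below $T$, then $p$ is unramified in $F'$, so $p\notin\Sigma'$. If $p\in\Sigma$ lies below $T$, it splits in an imaginary quadratic subfield of $F_0$. This gives (3).

In case (a), choose an imaginary quadratic field $Q$ in which all primes below $T$ split, and take $F_0'=M_sQ$ and $F'=FM_sQ$. The embedding $FM_s\to F_v$ extends to $F'$, and (3) holds by the choice of $Q$.

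In both cases the embedding $F'\to F_v$ defines the place $v'$ in (2). Finally, $F'/F$ and $F'/F_0'$ are $\ell$-towers because they are obtained from $\ell$-towers by forming composita.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{degone} gives a determinant $D:G_{F,\Sigma}\to A(K)/I_0$ with $I_0$ small. If, in case (a), $F$ contains an imaginary quadratic field $Q$, we apply it with the base field $F_0Q$; this justifies the last sentence of Remark \ref{limits}.

For a set $T$ of finite places outside $\Sa$, let $I(T)\supset I_0$ be the smallest ideal modulo which $D|_{G_{F_v}}=\cD_v$ for all $v\in T$. We claim that $I(T)$ is small, with a bound independent of $T$. Since $A(K)$ is finite, we may assume that $T$ is finite. Such a set is a union of at most $[F:\Q]$ subsets in each of which the residue characteristics are distinct. So we may assume that Lemma \ref{move} applies to $T$.

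Let $F'$, $F_0'$ and $\Sigma'$ be given by that lemma. Let $\cW'$ be the set of finite places of $F'$ that are prime to $\ell$ and of degree one over $F$. Such a place lies over a split place in each step of the tower $F'/F$. Applying Proposition \ref{transfer}(2) to each step and composing, we obtain a $\Sigma'$-good subgroup $K'\leq\GL_n(\A_{F'}^\infty)$, a small ideal $I_1$, and a homomorphism
\[
A^{\cW'}(K')\to A(K)/I_1
\]
carrying $\cD_w$ to $\cD_v$ whenever $w\in\cW'$ lies above $v$.

Now apply Proposition \ref{degone} to $F'/F_0'$ and $K'$. The places of $F'$ of degree one over $\Q$ have density one. So the resulting determinant is defined over the image of $A^{\cW'}(K')$, and we can push it forward. We get a determinant $D'$ of $G_{F'}$ with values in $A(K)/I_2$, for a small ideal $I_2$, such that
\begin{equation}\label{last}
D'|_{G_{F'_w}}=\cD_v
\end{equation}
for every $w\mid v$ that is admissible for $(F_0',\Sigma')$ and has degree one over both $F$ and $F_0'$.

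Modulo $I_0+I_2$, the determinants $D'$ and $D|_{G_{F'}}$ agree at all places of degree one over $\Q$ that are not above $\Sigma'$. By Chebotarev they are equal. For $v\in T$ we have $G_{F'_{v'}}=G_{F_v}$, and \eqref{last} applies to $w=v'$. Hence $I(T)\subset I_0+I_2$, and the claim is proved.

Let $\cV$ be the set of all finite places outside $\Sa$. By Chebotarev and (D1), $D\bmod I(\cV)$ is defined over $A^{\cV}(K)/(I(\cV)\cap A^{\cV}(K))$, and the equalities $D|_{G_{F_v}}=\cD_v$ for $v\in\cV$ hold over this ring. We extend scalars along $A^{\cV}(K)\subset\mathbf{T}^{\Sa}(K,1)$ and take for $I$ the ideal generated by $I(\cV)\cap A^{\cV}(K)$.

Every field used above has degree at most $2[F:\Q]^2$, and every rank is at most $n[F:\Q]$. So the exponent of $I$ is bounded in terms of $n$ and $[F:\Q]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char0}]
Choose $\Sigma$ as in Theorem \ref{main}, containing also the primes below the ramified places of $\pi$. If $F$ has a real place then $\ell=2$, and we may twist $\pi$ by a quadratic character without changing the statement. After such a twist, $\iota^{-1}\pi^\infty$ occurs in the cohomology of an algebraic local system on $X_K$ for some $\Sigma$-good $K$; see \cite[\S3.5]{Clo90}.

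Choose a lattice in this local system and reduce it modulo the maximal ideal. The reduction becomes trivial after shrinking $K$ at $\ell$. By the Hochschild--Serre spectral sequence, the reduction of the character of $\bigotimes_{v\nmid\ell}\mathfrak{Z}_v$ on $\iota^{-1}\pi^\infty$ then occurs in $H^*(X_K,\Flb)$ for this smaller $K$. Theorem \ref{main} and (D4) give a representation $\overline{r}_\iota(\pi)$. It has the required property at all $v\nmid2$ in case (a), and at all admissible $v$ in case (b).

In case (b), let $v\mid p$ be any finite place with $p\neq\ell$. Choose an imaginary quadratic field $Q$ in which $p$ splits and some prime outside $\Sigma$ ramifies. By \cite{AC89}, the base change $\pi_{FQ}$ is cuspidal and regular algebraic, and its components at the two places above $v$ are $\pi_v$. The tower $FQ/F_0Q$ is of kind (b), and $p$ splits in the subfield $Q$ of $F_0Q$. So $\overline{r}_\iota(\pi_{FQ})$ has the required property at these places. By Chebotarev it is the semisimplification of $\overline{r}_\iota(\pi)|_{G_{FQ}}$, which proves the property at $v$.
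\end{proof}

\end{document}
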